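\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\calk}{\mathcal K}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vp}{\varphi}

\title[Auxiliary polynomials and the GGL conjecture]{Auxiliary differential polynomials and the Green--Griffiths--Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
According to a conjecture of Green, Griffiths and Lang, the nonconstant entire curves in a projective variety of general type all lie in one proper subvariety. B\'erczi derived this for generic hypersurfaces $X\subset\PP^{n+1}$ of degree at least $2n^{10}$ from a positivity conjecture on Thom polynomials. We give a short unconditional proof, which shows that a generic hypersurface of degree at least $(4n+4)^3$ contains no nonconstant entire curve at all. It consists of a count of monomials, a Taylor expansion and an application of the lemma on the logarithmic derivative.
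\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of general type. The Green--Griffiths--Lang (GGL) conjecture \cite{gg,lang} asks for a proper subvariety $Y\subsetneq X$ containing the image of every nonconstant holomorphic map $\CC\to X$. If there are no such maps, $X$ is called hyperbolic. For compact manifolds this agrees with hyperbolicity in the sense of Kobayashi \cite{brody}.

For generic hypersurfaces $X\subset\PP^{n+1}$ of large degree $d$, the standard approach is due to Siu \cite{siu} and builds on work of Clemens \cite{clemens} and Voisin \cite{voisin}. Diverio, Merker and Rousseau \cite{dmr} used it to prove the GGL conjecture for $d\ge2^{n^5}$. B\'erczi \cite[Theorem 1.3]{berczi} reached the polynomial bound $d\ge2n^{10}$, assuming a conjecture on Thom polynomials of Morin singularities. B\'erczi and Kirwan \cite{bk} then obtained $d\ge16n^3(5n+4)$ unconditionally, by non-reductive geometric invariant theory. The simplest proof of a polynomial bound known to us is that of Cadorel \cite{cadorel}, who works with Green--Griffiths jets and obtains $d>\frac{153}{4}n^5$. An argument of Riedl and Yang \cite{ry} turns the last two results into hyperbolicity statements, with $2n-1$ in place of $n$. Hyperbolicity in much higher degree had been proved by Siu \cite{siu} and Brotbek \cite{brotbek}. In recent preprints, Guo, Hou and Xie prove the GGL conjecture for surfaces \cite{ghx2}, and hyperbolicity in the optimal degrees for almost every hypersurface of large dimension \cite{ghx}. The latter result concerns a set of full measure. Here \emph{generic} always refers to a nonempty Zariski open set.

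The proofs in \cite{dmr,berczi,bk,cadorel} have two parts. First, a negatively twisted jet differential on $X$ is produced from Morse inequalities, which requires estimating an intersection number on a compactified jet bundle. This differential is then extended to nearby hypersurfaces and differentiated, using the global generation theorem for slanted vector fields \cite{merker,darondeau}. In this paper both parts are replaced by elementary arguments about a single polynomial on an affine space.

Put $N=n+1$. Let $V$ be the space of forms of degree $d$ on $\CC^{N+1}$, which we also regard as polynomials of degree at most $d$ on $\CC^N$. Let $J$ be the affine space of $k$-jets of germs $\gamma:(\CC,0)\to\CC^N$, with coordinates $x_i^{(j)}=\gamma_i^{(j)}(0)$ for $1\le i\le N$ and $0\le j\le k$. We give $x_i^{(j)}$ \emph{degree} $1$ and \emph{weight} $j$. The jet $\xi$ of $\gamma$ is \emph{regular} if $\gamma'(0)\ne0$, and we then set
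\[
K_\xi=\{G\in V:\ (G\circ\gamma)^{(j)}(0)=0\ \text{ for }1\le j\le k\}.
\]
Our technical result is the following criterion.

\begin{theorem}\label{criterion}
Let $1\le k<d$, and let $m,\mu,r$ be positive integers with
\begin{equation}\label{gap}
r(d+1)>m+(k+2)\mu.
\end{equation}
Let $Q$ be a polynomial on $V\times J$ of weight at most $m$ and degree at most $\mu$ in the variables of $J$. Assume that $Q(\,\cdot\,,\xi)$ vanishes to order $r$ along $K_\xi$ for every regular jet $\xi$. Then the hypersurface $\{F=0\}\subset\PP^{N}$ is hyperbolic for every $F\in V$ such that $Q(F,\cdot\,)$ is not the zero polynomial.
\end{theorem}

No bound is imposed on the degree of $Q$ in the variables of $V$, so $Q$ can be found by linear algebra over the field $\CC(V)$. What matters is its multiplicity at the points $(F,\xi)$, and this is at most $\mu$ as soon as $Q(F,\cdot\,)\ne0$. Along an entire curve, an initial form of $Q$ therefore gives a moving form of small degree on $V$ which vanishes to high order along a moving subspace. Its coefficients grow too slowly for this to be possible.

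A count of monomials produces a nonzero $Q$, and we obtain

\begin{theorem}[Polynomial GGL theorem]\label{main}
Let $n\ge2$, and let $X\subset\PP^{n+1}$ be a generic hypersurface of degree $d\ge(4n+4)^3$. Then every holomorphic map $\CC\to X$ is constant. In particular, the GGL conjecture holds, with $Y=\emptyset$, for generic smooth hypersurfaces of degree $d\ge2n^{10}$.
\end{theorem}

This contains \cite[Theorem 1.3]{berczi}, where $n\ge2$ is implicit, since conics and plane cubics must be excluded. Neither the residue formula nor the positivity conjecture of that paper is used or proved here. For large $n$ the same argument works for $d\ge9n^2\log^2n$; see \S\ref{sec:bound}.

The only results we quote are the classical facts of Nevanlinna theory in Theorem \ref{lld}, but several ideas are borrowed. An auxiliary polynomial of high vanishing order, found by a probabilistic count, is the starting point of Roth's method \cite{roth}. Siu \cite{siu} constructs jet differentials by counting coefficients after eliminating the derivatives of one coordinate. Averages over a simplex like those in \S\ref{sec:aux} appear in \cite{gg,demailly}. Varying the equation by means of low degree sections, as in Lemma \ref{point}(2), goes back to \cite{clemens,voisin} and also underlies the slanted vector fields. Our last analytic step follows the proof of the vanishing theorem for jet differentials by logarithmic derivatives \cite{sy}. Finally, \cite{ghx} also ends by comparing two growth estimates for a moving tensor on the space of equations, although the tensor is obtained there in a quite different way.

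\section{Jets and spaces of forms}\label{sec:jets}

Throughout, $N\ge2$ and $1\le k<d$. The homogeneous coordinates are $Z_0,\ldots,Z_N$, and $x_i=x_i^{(0)}=Z_i/Z_0$. We fix Hermitian norms on all vector spaces.

A polynomial \emph{vanishes to order $r$} along a set if all its partial derivatives of order less than $r$ vanish there. For a linear subspace, given in linear coordinates by $y_1=\cdots=y_l=0$, this means that every monomial has degree at least $r$ in $y_1,\ldots,y_l$. In that case the property passes to homogeneous components.

\subsection{Forms which are constant along a jet}

Let $D$ be the derivation with $Dx_i^{(j)}=x_i^{(j+1)}$, so that $K_\xi$ is defined by the linear equations $D^jG(\xi)=0$, $1\le j\le k$. Write $J^\reg$ for the set of regular jets, and put
\[
\calk=\{(G,\xi)\in V\times J^\reg:\ G\in K_\xi\}.
\]

\begin{lemma}\label{bundle}
The set $\calk$ is an algebraic vector subbundle of $V\times J^\reg$. The function $\partial G/\partial x_N$, evaluated at the base point of $\xi$, is nonzero on a dense open subset of $\calk$.
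\end{lemma}

\begin{proof}
Let $\xi$ have base point $p$, and choose $i$ with $x_i'(\xi)\ne0$. For $G_l=(x_i-p_i)^l$, the matrix $(D^jG_l(\xi))_{1\le j,l\le k}$ is triangular with nonzero diagonal. Hence the equations of $K_\xi$ have constant rank $k$, and $\calk$ is a subbundle. In particular it is irreducible. The given function equals $1$ at the point of $\calk$ formed by $G=x_N$ and the jet of $t\mapsto(t,0,\ldots,0)$.
\end{proof}

\subsection{Forms with a multiple point}

For $z\in\CC^{N+1}\setminus\{0\}$, let $M_z\subset V$ consist of the forms vanishing to order $k+1$ at $z$. By the chain rule,
\begin{equation}\label{inclusion}
M_z\subset K_\xi\quad\text{for every regular jet $\xi$ based at $[z]$.}
\end{equation}
The partial derivatives of order $k$ in $Z_0,\ldots,Z_N$ define a linear map
\[
\pi_z:V\to\CC^{\binom{N+k}{k}},\qquad \pi_z(G)=(\partial^\alpha G(z))_{|\alpha|=k}.
\]

\begin{lemma}\label{point}
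\begin{enumerate}
\item The map $\pi_z$ is surjective with kernel $M_z$. It has a right inverse of norm at most $c\|z\|^{k-d}$, with $c$ independent of $z$.
\item Given $w\ne0$ and $G\in M_w$, there is a homogeneous polynomial map $z\mapsto G_z\in V$ of degree $k+1$ such that $G_w=G$ and $G_z\in M_z$ for all $z\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the first assertion we may change coordinates linearly so that $z=(1,0,\ldots,0)$. Then $\partial^\alpha G(z)$ is a nonzero multiple of the coefficient of $Z_0^{d-k}Z^\alpha$ in $G$. These are exactly the monomials of degree at most $k$ in $Z_1,\ldots,Z_N$, and the remaining monomials span $M_z$. The right inverse $\pi_z^*(\pi_z\pi_z^*)^{-1}$ is continuous in $z$, hence bounded on the unit sphere. The estimate follows from $\pi_{\lambda z}=\lambda^{d-k}\pi_z$.

(2) We may assume that $w=(1,0,\ldots,0)$ and, by linearity, that $G=Z^\alpha Z_{i_0}\cdots Z_{i_k}$ with all $i_l\ge1$. Take $G_z=Z^\alpha\prod_{l=0}^k(z_0Z_{i_l}-z_{i_l}Z_0)$.
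\end{proof}

\section{Construction of the auxiliary polynomial}\label{sec:aux}

Write $H_k=1+\frac12+\cdots+\frac1k$.

\begin{proposition}\label{aux}
Let $3\le k<d$, and let $\tau>0$ satisfy $(kd)^N(N\tau)^k<1$. For every sufficiently large integer $a$ there is a nonzero polynomial $Q$ on $V\times J$, of weight at most $ka$ and degree at most $(H_k+1)a$ in the variables of $J$, which vanishes to order $\lceil\tau a\rceil$ along $\calk$.
\end{proposition}

\begin{proof}
\emph{The linear system.} Let $F$ be the universal element of $V$. Its coefficients are the variables of $\CC[V]$, and $D$ treats them as constants. Put $F_i=\partial F/\partial x_i$. On the open set $\{F_N\ne0\}\subset V\times J$ define, for $1\le j\le k$,
\[
u_{ij}=D^{j-1}\Big(\frac{x_i'}{F_N}\Big)\quad(i<N),\qquad
u_{Nj}=D^{j-1}\Big(\frac{DF}{F_N}\Big).
\]
By the Leibniz rule, $u_{N1},\ldots,u_{Nk}$ vanish on $\calk\cap\{F_N\ne0\}$. We also have
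\[
x_i'=F_Nu_{i1}\quad(i<N),\qquad x_N'=u_{N1}-\sum_{i<N}F_iu_{i1}.
\]
Apply $D$ repeatedly, using these formulas and $Du_{ij}=u_{i,j+1}$. With indeterminates $U_{ij}$ of weight $j$, we obtain by induction
\[
x_i^{(j)}=S_{ij}(x,u),\qquad S_{ij}\in\CC[V][x,U]\qquad(1\le j\le k),
\]
where $S_{ij}$ has weight $j$ in $U$ and degree at most $j(d-1)$ in $x=(x_1,\ldots,x_N)$.

Let $Q$ be a linear combination, with unknown coefficients in $\CC(V)$, of the monomials on $J$ of weight at most $ka$ and degree at most $(H_k+1)a$. Substituting the $S_{ij}$ turns $Q$ into a polynomial $\tilde Q(x,U)$ of weight at most $ka$ in $U$. Since $H_k+1\le k$, its degree in $x$ is at most $(H_k+1)a+ka(d-1)\le kad$. We impose the following homogeneous linear equations on the unknowns:
\begin{equation}\label{system}
\text{$\tilde Q$ has no monomial of degree $<\tau a$ in $U_{N1},\ldots,U_{Nk}$.}
\end{equation}
Suppose that there is a nonzero solution. After clearing denominators, its coefficients lie in $\CC[V]$. Then $Q=\tilde Q(x,u)$ vanishes to order $\lceil\tau a\rceil$ along $\calk\cap\{F_N\ne0\}$, and hence along $\calk$ by Lemma \ref{bundle}. It therefore suffices to show that there are more unknowns than equations.

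\emph{The count.} The monomials of weight at most $ka$ in the $x_i^{(j)}$ with $j\ge1$, and likewise those in the $U_{ij}$, are indexed by
\[
I_a=\Big\{\alpha\in\ZZ_{\ge0}^{N\times k}:\ \sum_{i,j}j\alpha_{ij}\le ka\Big\}.
\]
For real $y$ there are at least $y_+^N/N!$ monomials in $x$ of degree at most $y$, where $y_+=\max(y,0)$. Thus
\begin{align}
\#\,\text{unknowns}&\ \ge\ \frac1{N!}\sum_{\alpha\in I_a}\big((H_k+1)a-|\alpha|\big)_+^N,\label{unknowns}\\
\#\,\text{equations}&\ \le\ \binom{kad+N}{N}\cdot\#\Big\{\alpha\in I_a:\ \sum_j\alpha_{Nj}<\tau a\Big\}.\label{equations}
\end{align}
Divide both right hand sides by $|I_a|\,a^N/N!$ and let $a\to\infty$. In the variables $b_{ij}=j\alpha_{ij}/a$ they become Riemann sums over the simplex
\[
\Delta=\Big\{b\in\RR_{\ge0}^{N\times k}:\ \sum_{i,j}b_{ij}\le k\Big\},\qquad \vol\Delta=\frac{k^{Nk}}{(Nk)!}.
\]

For \eqref{unknowns}, the limit is the mean of $(H_k+1-\sum_{i,j}b_{ij}/j)_+^N$ over $\Delta$. Every coordinate of the barycentre of $\Delta$ equals $k/(Nk+1)<1/N$, so the mean of $\sum_{i,j}b_{ij}/j$ is less than $H_k$. Since $y\mapsto y_+^N$ is convex, the limit is at least $1$.

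For \eqref{equations}, the limit is $(kd)^N\vol\Delta'/\vol\Delta$, where $\Delta'\subset\Delta$ is given by $\sum_jb_{Nj}/j<\tau$. The set $\Delta'$ lies in the product of the simplices
\[
\Big\{\sum_{i<N}\sum_jb_{ij}\le k\Big\}\subset\RR_{\ge0}^{nk},\qquad
\Big\{\sum_jb_{Nj}/j\le\tau\Big\}\subset\RR_{\ge0}^{k},
\]
whose volumes are $k^{nk}/(nk)!$ and $\tau^k$. This limit is therefore at most
\[
(kd)^N\,\frac{(Nk)!}{(nk)!\,k^k}\,\tau^k\ \le\ (kd)^N(N\tau)^k\ <\ 1.
\]
Hence \eqref{system} has a nonzero solution for large $a$.
\end{proof}

\section{Expansion along an entire curve}\label{sec:expansion}

\subsection{The logarithmic derivative}

Every holomorphic map $\CC\to\PP^N$ lifts to a holomorphic map $f=(f_0,\ldots,f_N):\CC\to\CC^{N+1}\setminus\{0\}$. Write $\langle\psi\rangle_R$ for the mean of a function $\psi$ over the circle $|t|=R$, and put $T_f(R)=\langle\log\|f\|\rangle_R$.

\begin{theorem}[Nevanlinna; see \cite{hayman,ru}]\label{lld}
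Suppose that no $f_i$ is identically zero and that the functions $\vp_i=f_i/f_0$ are not all rational. Then $T_f(R)\to\infty$, and for all $i$ and $j$
\[
\big\langle\log^+|\vp_i^{(j)}/\vp_i|\big\rangle_R=o(T_f(R))
\]
as $R\to\infty$ outside a set of finite Lebesgue measure.
\end{theorem}

In its usual form, the lemma on the logarithmic derivative bounds this mean by $O(\log^+T(R,\vp_i)+\log R)$, where $T(R,\vp_i)$ is the Nevanlinna characteristic. The form above follows because $T(R,\vp_i)\le T_f(R)+O(1)$, and $T(R,\vp)/\log R\to\infty$ when $\vp$ is not rational.

\subsection{The initial form}

\begin{lemma}\label{initial}
Let $Q$ be as in Theorem \ref{criterion}, and fix $F\in V$ with $Q(F,\cdot\,)\ne0$. Let $\Xi$ be a nonempty set of regular jets such that $F\in K_\xi$ for all $\xi\in\Xi$. Then there is a polynomial $C(G,\xi)$ on $V\times J$ with the following properties.
\begin{enumerate}
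\item It is homogeneous of some degree $s\le\mu$ in $G$, and has weight at most $m$ and degree at most $\mu$ in $\xi$.
\item $C(\,\cdot\,,\xi)\ne0$ for some $\xi\in\Xi$.
\item $C(\,\cdot\,,\xi)$ vanishes to order $r$ along $K_\xi$ for every $\xi\in\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Taylor expansion
\begin{equation}\label{taylor}
Q(F+G,\xi+\eta)=\sum_{s,\beta}Q_{s,\beta}(G,\xi)\,\eta^\beta,
\end{equation}
with $Q_{s,\beta}$ homogeneous of degree $s$ in $G$. Call $(s,\beta)$ \emph{active} if $Q_{s,\beta}(\,\cdot\,,\xi)\ne0$ for some $\xi\in\Xi$. For each $\xi$, the polynomial $\eta\mapsto Q(F,\xi+\eta)$ is nonzero of degree at most $\mu$. So some pair $(0,\beta)$ with $|\beta|\le\mu$ is active. Choose an active pair with $s+|\beta|$ minimal and, subject to this, with $|\beta|$ minimal. Then $C=Q_{s,\beta}$ satisfies (1) and (2).

To prove (3), fix $\xi\in\Xi$. Since $\calk$ is a subbundle, there are maps $\Phi_\eta\in\GL(V)$, holomorphic in $\eta$ near $0$, with $\Phi_0=\mathrm{id}$ and $\Phi_\eta(K_\xi)=K_{\xi+\eta}$. As $F\in K_\xi$, the polynomial
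\begin{equation}\label{straight}
G\longmapsto Q\big(\Phi_\eta(F+G),\xi+\eta\big)
\end{equation}
vanishes to order $r$ along the fixed subspace $K_\xi$ for every small $\eta$. The same then holds for the coefficient of $\eta^\beta$ in \eqref{straight}, and for the part of that coefficient of degree $s$ in $G$. We claim that this part is $C(G,\xi)$.

Indeed, $\Phi_\eta(F+G)=F+G+E(G,\eta)$ with $E(G,0)=0$, so \eqref{straight} arises from \eqref{taylor} by substituting $G+E$ for $G$. In the term of an active pair $(s',\beta')$, the substitution creates only additional terms of total degree at least $s'+|\beta'|$ in $(G,\eta)$ and of degree greater than $|\beta'|$ in $\eta$. If one of them had type $(s,\beta)$, we would have $s'+|\beta'|\le s+|\beta|$ and $|\beta'|<|\beta|$. This contradicts the choice of $(s,\beta)$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}: the growth estimate}

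Suppose that $Q(F,\cdot\,)\ne0$, and that $f:\CC\to\CC^{N+1}\setminus\{0\}$ lifts a nonconstant entire curve in $\{F=0\}$. Replacing $f(t)$ by $f(e^t)$, we may assume that $f$ is periodic. Next replace $(F,f)$ by $(F\circ A^{-1},Af)$ for a generic $A\in\GL_{N+1}(\CC)$. This preserves the open condition $Q(F,\cdot\,)\ne0$ and ensures that no $f_i$ is identically zero. Some $\vp_i=f_i/f_0$ is nonconstant and periodic, hence not rational, so Theorem \ref{lld} applies. Put
\[
\Lambda=\max_{1\le i\le N,\ 0\le j\le k}|\vp_i^{(j)}/\vp_i|\ \ge1.
\]
Below, $c$ denotes various constants independent of $t$.

\emph{Step 1: a form with entire coefficients.} Let $\Omega$ be the set of $t$ with $f_0(t)\ne0$ and $(\vp_1'(t),\ldots,\vp_N'(t))\ne0$. Its complement is discrete. For $t\in\Omega$ the jet $\xi(t)=(\vp_i^{(j)}(t))$ is regular, and $F\in K_{\xi(t)}$. Apply Lemma \ref{initial} to $\Xi=\xi(\Omega)$, and set
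\[
C_t(G)=f_0(t)^{m+\mu}\,C(G,\xi(t)).
\]
The function $f_0^{j+1}\vp_i^{(j)}$ is entire. It equals $f_0^jf_i\,\vp_i^{(j)}/\vp_i$, so its modulus is at most $\|f\|^{j+1}\Lambda$. In each monomial of $C$, the sum of $j+1$ over the factors $x_i^{(j)}$ is at most $m+\mu$. Hence the coefficients of the form $C_t$ extend to entire functions of $t$, and
\begin{equation}\label{size}
\|C_t\|\le c\,\|f(t)\|^{m+\mu}\Lambda(t)^\mu.
\end{equation}

\emph{Step 2: a small entire function.} Let $\rho$ be the largest integer such that $C_t$ vanishes to order $\rho$ along $M_{f(t)}$ for all $t\in\Omega$. Lemma \ref{initial} and \eqref{inclusion} give
\[
r\le\rho\le s\le\mu.
\]
By continuity and Lemma \ref{point}(2), the same vanishing holds for all $t\in\CC$.

For $G,P\in V$, let $B_t(G,P)$ be the coefficient of $\varepsilon^\rho$ in $C_t(G+\varepsilon P)$. It is bihomogeneous of bidegree $(s-\rho,\rho)$. If $G\in M_{f(t)}$, then $B_t(G,P)$ depends on $P$ only through $\pi_{f(t)}(P)$. To see this, complete the components $y$ of $\pi_{f(t)}$ to linear coordinates $(y,\tilde y)$ on $V$. Every monomial $y^\alpha\tilde y^{\sigma}$ of $C_t$ has $|\alpha|\ge\rho$, and $y(G)=0$. The monomial therefore contributes $y(P)^\alpha\tilde y(G)^{\sigma}$ if $|\alpha|=\rho$, and nothing otherwise.

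By the maximality of $\rho$, there are $t_0\in\Omega$, $G\in M_{f(t_0)}$ and $P_0\in V$ with $B_{t_0}(G,P_0)\ne0$. Extend $G$ to a family $G_z$ by Lemma \ref{point}(2), and put $v=\pi_{f(t_0)}(P_0)$. For $t\in\CC$ define
\[
g(t)=B_t(G_{f(t)},P),\quad\text{where $P$ is any solution of }\pi_{f(t)}(P)=v.
\]
This does not depend on the choice of $P$, and $g(t_0)\ne0$. Since $\pi_{f(t)}$ is surjective, near every point $P$ can be chosen holomorphically in $t$. Thus $g$ is entire.

To estimate $g(t)$, choose instead a solution with $\|P\|\le c\|f(t)\|^{k-d}$, as Lemma \ref{point}(1) allows. Using \eqref{size} and $\|G_z\|\le c\|z\|^{k+1}$, we find
\begin{equation}\label{small}
|g|\le c\,\|f\|^{m+\mu+(s-\rho)(k+1)-\rho(d-k)}\Lambda^\mu=c\,\|f\|^{-\delta}\Lambda^\mu,
\end{equation}
where, by \eqref{gap},
\[
\delta=\rho(d+1)-m-\mu-s(k+1)\ \ge\ r(d+1)-m-(k+2)\mu\ >\ 0.
\]

\emph{Step 3: the contradiction.} Take logarithms in \eqref{small} and average over $|t|=R$. The function $\log|g|$ is subharmonic and not identically $-\infty$, so its means are bounded below for $R\ge1$. By Theorem \ref{lld},
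\[
\delta\,T_f(R)\le\mu\,\langle\log\Lambda\rangle_R+O(1)=o(T_f(R))
\]
outside a set of finite measure. This is impossible, and Theorem \ref{criterion} is proved. \qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\begin{proposition}\label{numerical}
Suppose that, for some integer $k\ge3$,
\begin{equation}\label{condition}
d>N(k+2)(H_k+2)\,(kd)^{N/k}.
\end{equation}
Then a generic hypersurface of degree $d$ in $\PP^N$ is hyperbolic.
\end{proposition}

\begin{proof}
Put $\tau=(k+2)(H_k+2)/d$. By \eqref{condition} we have $k<d$ and $(kd)^N(N\tau)^k<1$. Take $a$ and $Q$ from Proposition \ref{aux}, and set $m=ka$, $\mu=\lfloor(H_k+1)a\rfloor$ and $r=\lceil\tau a\rceil$. Then
\[
m+(k+2)\mu<(k+2)(H_k+2)a=\tau ad\le rd,
\]
so Theorem \ref{criterion} applies. Since $Q\ne0$, the forms $F$ with $Q(F,\cdot\,)\ne0$ make up a nonempty Zariski open subset of $V$.
\end{proof}

It remains to check \eqref{condition} for $N\ge3$ and $d\ge(4N)^3$. Take $k=10N$. The right hand side is then proportional to $d^{1/10}$, so it suffices to treat $d=(4N)^3$. Write $N=3\nu$ with $\nu\ge1$ real, so that $k=30\nu$ and $d=1728\nu^3$. Since $H_{30}<4$ and $51840<3^{10}$, we have
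\begin{gather*}
k+2\le32\nu,\qquad H_k+2<6+\log\nu\le6\nu^{1/6},\\
(kd)^{1/10}=(51840\,\nu^4)^{1/10}<3\nu^{2/5}.
\end{gather*}
The right hand side of \eqref{condition} is therefore less than
\[
3\nu\cdot32\nu\cdot6\nu^{1/6}\cdot3\nu^{2/5}\le1728\nu^3=d.
\]
This proves the first assertion of Theorem \ref{main}. The second follows because $(4n+4)^3\le216n^3\le2n^{10}$ for $n\ge2$. \qed

\section{On the degree bound}\label{sec:bound}

The choice $k=10N$ gives one formula for all dimensions. In large dimension it is better to take slightly longer jets.

\begin{proposition}
For all sufficiently large $n$, a generic hypersurface in $\PP^{n+1}$ of degree $d\ge9n^2\log^2n$ is hyperbolic.
\end{proposition}

\begin{proof}
Take $k=\lceil3N\log N\rceil$. As $N/k<1$, it suffices to check \eqref{condition} at the real value $d=9n^2\log^2n$. There $\log(kd)\sim3\log N$, so $(kd)^{N/k}\to e$. Also $H_k\sim\log N$. The right hand side of \eqref{condition} is thus $(3e+o(1))n^2\log^2n$, and $3e<9$.
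\end{proof}

Condition \eqref{condition} forces $k>N$ and hence $d>N^2$. It therefore cannot reach the linear degrees which \cite{ghx} obtains for almost every hypersurface.

\end{document}
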